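# Periodic orbits of Anosov flows in an arbitrary homology class

Claude

*Autonomous unpublished manuscript*

**Abstract.** We determine the growth of the number of periodic orbits of a transitive Anosov flow in a fixed homology class, with no hypothesis on its winding cycles. The number of orbits of length at most $T$ is bounded, or is asymptotic to $CT^n$, or has exact order $e^{hT}T^a(\log T)^b$, where $a$ is a dyadic rational and $b$ is a non-negative integer. Every such pair $(a,b)$ occurs for a flow on a 3-manifold.

## 0. Introduction

Let $\phi_t:M\to M$ be a transitive Anosov flow on a closed manifold with first Betti number $k\ge1$. Each prime periodic orbit $\gamma$ has a length $l(\gamma)$ and a homology class $[\gamma]$, which we take modulo torsion and regard as an element of $\mathbb Z^k$. The dynamical analogue of counting primes in a progression is to find, for fixed $\alpha\in\mathbb Z^k$, the growth of
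$$\pi(T,\alpha)=\#\{\gamma : l(\gamma)\le T,\ [\gamma]=\alpha\}.$$

What is known depends on the compact convex set $\mathcal B_\phi\subset H_1(M,\mathbb R)$ of winding cycles of invariant probability measures. If $0$ is an interior point and $\phi$ is weak-mixing, then
$$\pi(T,\alpha)\sim C(\alpha)\,\frac{e^{h^*T}}{T^{1+k/2}},\qquad\text{as }T\to+\infty,\tag{1}$$
for some $h^*>0$. This was proved for geodesic flows in [13], [15], [18], [19], extended in [14], and proved in general by Sharp [21]; see also [2]. If $0\notin\mathcal B_\phi$, the flow has a global cross-section and every class contains finitely many orbits [11].

The case $0\in\partial\mathcal B_\phi$ has remained open. Risager and Sharp [20] showed that *pairs* of orbits with a fixed homology difference obey one law in all three cases. For single orbits, they pointed out that the boundary case was not understood and that both polynomial and exponential growth are possible (compare Anantharaman [1]). This case includes every transitive Anosov flow on a 3-manifold which has a non-separating transverse torus but no global cross-section, such as many of the flows in [4], [5]. Marty [16] relates it to partial cross-sections.

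Here we treat all cases at once. Weak-mixing is not inherited by invariant subsets, so to exclude oscillation we use the following condition instead:

$(*)$ *each finite-dimensional $\mathbb Q$-subspace of $\mathbb R$ contains the lengths of only finitely many prime orbits.*

It holds if the lengths are linearly independent over $\mathbb Q$, and hence for a residual set of time changes of any Anosov flow.

**Theorem 1.** *Let $\phi_t:M\to M$ be a transitive Anosov flow and let $\alpha\in\mathbb Z^k$. Exactly one of the following holds.*

1. *The class $\alpha$ contains finitely many periodic orbits.*
2. *There are $C>0$ and an integer $n\ge1$ such that $\pi(T,\alpha)\sim CT^n$.*
3. *There are $h_\alpha>0$, $a\in\mathbb Z[\frac12]$ and an integer $b\ge0$ such that*
$$\pi(T,\alpha)\asymp e^{h_\alpha T}\,T^a(\log T)^b .$$

*In the third case, if $\phi$ satisfies $(*)$, there is $C>0$ such that*
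$$\pi(T,\alpha)\sim C\,e^{h_\alpha T}\,T^a(\log T)^b,\qquad\text{as }T\to+\infty .$$
*Without $(*)$, for each $\epsilon>0$ the ratio of $\int_T^{T+\epsilon}\pi(t,\alpha)\,dt$ to $e^{h_\alpha T}T^a(\log T)^b$ differs by $o(1)$ from an almost periodic function. As $\alpha$ varies, $h_\alpha$ takes only finitely many values.*

*Remark.* The numbers $h_\alpha,a,b$ are given by formulae (3) and (5) below, in terms of the pressure functions of finitely many invariant subsets. We do not obtain a closed formula for $C$. The flow need only be $C^1$. The proof applies to any hyperbolic basic set, and so also to non-transitive Anosov flows.

In (1) the exponent of $T$ is always a negative half-integer and there is no logarithm. Our second result shows that no such restriction holds in general.

**Theorem 2.** *For every $a\in\mathbb Z[\frac12]$ and every integer $b\ge0$, there are a transitive Anosov flow on a closed 3-manifold and a class $\alpha$ such that*
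$$\pi(T,\alpha)\asymp e^{T}\,T^a(\log T)^b .$$

The dyadic exponents arise as follows. An orbit in the class $\alpha$ follows certain invariant subsets, switching between them a bounded number of times. Following one subset for time $t$ moves its homology by a drift of order $t$ and a fluctuation of order $\sqrt t$. A subset with an unwanted drift can be followed for time $T^{1/2}$ if the fluctuations of another subset cancel that drift. Its own fluctuations may then allow a third subset to be followed for time $T^{1/4}$, and so on. The simplest model is $\sum_n\binom{2T-2n}{T}\binom{2n}{n}$, which has order $4^TT^{-1/4}$.

The use of twisted transfer operators follows [14], [15], [19], [21], and the polyhedral cone of homology directions goes back to Fried [11]. Our comparison of scales is modelled on power counting for Feynman integrals [22]. In enumerative combinatorics, a polynomial–exponential dichotomy for related counting problems appears in [12], and dyadic exponents appear for positive algebraic systems in [3].

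Section 1 reduces the problem to counting paths in chains of graphs. Section 2 estimates the integrals which govern these counts, and section 3 carries out the counting. Theorems 1 and 2 are proved in section 4.

## 1. Anosov Flows and Words

We use standard facts about expansivity, shadowing and Markov sections from [7], and about pressure and transfer operators from [17]. The letters $C,c$ denote positive constants which may change from line to line.

For a finite alphabet $\mathcal A$ and $0<\vartheta<1$, give $\mathcal A^{\mathbb N}$ the metric $d(z,z')=\vartheta^n$, where $n$ is the length of the longest common prefix. Given a Lipschitz function $r$ on $\mathcal A^{\mathbb N}$, a map $f:\mathcal A\to\mathbb Z^k$ and a word $w$ with $|w|$ letters, put
$$r^w(z)=\sum_{i<|w|}r(\sigma^i(wz)),\qquad l(w)=r^w(w^\infty),\qquad f(w)=\sum_{i<|w|}f(w_i),$$
where $\sigma$ is the shift. Uniformly in $w$,
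$$|r^w(z)-r^w(z')|\le C\,d(z,z').\tag{2}$$

A set of words is *regular* if it consists of the labels of the paths from an initial vertex to a set of final vertices in a finite directed graph $\mathcal G$, whose edges are labelled by letters. We may assume that edges leaving the same vertex have different labels, and that every vertex lies on such a path. We then identify paths with words. Equivalently, membership of $w$ depends only on $\mathsf m(w)$, for some homomorphism $\mathsf m$ from words to a finite monoid. A *block* is a strongly connected subgraph of $\mathcal G$ with at least one edge.

A Markov coding miscounts the orbits which meet the boundaries of the sections. The usual correction [7] is an alternating sum. We cannot use it, because those orbits might carry the main term. We use the following exact coding instead.

**Proposition 1.** *There are a regular set of words $\mathcal W$, a positive Lipschitz function $r$ and a map $f$ with the following properties.*

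*(a) $\mathcal W$ is closed under cyclic permutations, powers and roots. The cyclic classes of its primitive words $w$ correspond bijectively to the prime orbits $\gamma$, with $l(w)=l(\gamma)$ and $f(w)=[\gamma]$.*

*(b) If a block is not a single cycle, then infinitely many prime orbits $\gamma$ have a multiple of $l(\gamma)$ equal to $l(q)$ for some closed path $q$ in the block.*

*Proof.* Take a Markov family of sections $R_i$ of size $\epsilon$, much smaller than the expansivity constant [7]. These are disjoint compact subsets of transversal discs $D_i$, and they come with a set of allowed transitions $i\to j$. Every allowed bi-infinite sequence is followed by an orbit, which meets the corresponding sections at time intervals in $(0,\epsilon]$. Every point of $R_i$ arises in this way from an allowed sequence through $i$.

The *itinerary* of an orbit is the list of all the sections it meets, in order. By expansivity it determines the orbit. Call a finite string *short* if it is read along some orbit segment of duration at most $2\epsilon$. There are finitely many short strings.

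Fix a large $K$. Let $X$ be the subshift of finite type consisting of the sequences whose substrings of length $K$ all occur in itineraries. A sequence $z\in X$ defines a pseudo-orbit whose jumps are exponentially small in $K$. This is shadowed by an orbit $O(z)$, which crosses the discs $D_{z_n}$ in order, at points $p_n$.

We claim that $p_n\in R_{z_n}$. In an itinerary, each position $n$ begins a short string ending at some $n'>n$ with $z_n\to z_{n'}$ allowed. Likewise, it ends a short string which begins at an allowed predecessor. These are local properties, so they hold in $X$. Iterating them from position $n$ gives an allowed sequence whose orbit stays within $O(\epsilon)$ of $O(z)$. By expansivity the two orbits coincide, which proves the claim. Thus $z$ is a subsequence of the itinerary of $O(z)$.

Let $\mathcal W$ be the set of words $w$ whose periodic repetition is an itinerary. A *refinement* of $w$ is obtained by replacing each cyclically consecutive pair of letters by a short string with the same two ends. If a word and one of its refinements both repeat to give elements of $X$, then expansivity shows that they define the same orbit, with the same crossing points. Hence $w\in\mathcal W$ if and only if $w^\infty\in X$ and no proper refinement $w'$ has $w'^\infty\in X$. The set $\{w:w^\infty\in X\}$ is regular, and regularity is preserved by finite-state transductions and Boolean operations. So $\mathcal W$ is regular.

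The time from $p_0$ to $p_1$ is a positive Hölder function on $X$. Extend it to the full two-sided shift. By Sinai's lemma [17, Proposition 1.2] and averaging, it is cohomologous to a positive function $r$ of the future coordinates, which is Lipschitz for a suitable $\vartheta$. Homology is a sum of terms depending on two consecutive letters. Taking such pairs as the new alphabet gives $f$, and (a) follows.

For (b), let $q$ be a closed path in the block. All its powers occur inside words of $\mathcal W$. So $q^\infty\in X$, and $l(q)$ is a multiple of the length of $O(q^\infty)$. Fix paths $p,p'$ such that $pqp'\in\mathcal W$ for all closed paths $q$ at some vertex of the block. These words code exponentially many orbits, and each of these orbits stays $O(\epsilon)$-close to $O(q^\infty)$ except for a bounded time. If there were only finitely many orbits $O(q^\infty)$, expansivity would allow only $O(T)$ such orbits of length at most $T$. ∎

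A *chain* $\mathcal C$ is a family of paths
$$w=p_0q_1p_1\cdots q_mp_m .$$
Here the $p_j$ are fixed, and $q_j$ ranges over all paths in a block $\mathcal G_j$ from the end of $p_{j-1}$ to the start of $p_j$. We require $w$ to determine the $q_j$, and we allow $m=0$.

Let $\Gamma\subset\mathbb Z^k$ be the semigroup generated by $0$ and the classes $f(q)$ of closed paths in the blocks. It spans a rational polyhedral cone. We call the chain *balanced* if this cone is a linear subspace. In that case $\Gamma$ is a group, and $f$ is constant modulo $\Gamma$ on $\mathcal C$.

**Lemma 1.** *For each $\alpha$, the words of $\mathcal W$ of class $\alpha$ are covered by finitely many disjoint balanced chains contained in $\mathcal W$.*

*Proof.* In any finite graph, the paths between two given vertices split into finitely many chains: record the edges used which lie in no strongly connected component. So $\mathcal W$ is a finite disjoint union of chains.

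Suppose a chain is not balanced. Choose $u\in\mathbb Z^k$ which is non-negative on its cone and not identically zero there. On each block, $\langle u,f\rangle$ has non-negative sums over closed paths. After adding the coboundary of an integer function on the vertices, it is non-negative on every edge.

A path of class $\alpha$ can then use the positive edges only a bounded number of times. Record the sequence of positive edges used in each $q_j$, and split the intervening paths, which use only zero edges, into chains. The cones of the resulting chains lie in $u^\perp$, so they have smaller dimension than the original cone. The process therefore terminates. ∎

## 2. Power Counting

Fix a balanced chain with $m\ge1$ blocks. Define
$$\mathfrak p_j(\xi)=\sup_\mu\frac{h_\sigma(\mu)+\langle\xi,\int f\,d\mu\rangle}{\int r\,d\mu},\qquad h=\min_{\xi\in\mathbb R^k}\ \max_j\ \mathfrak p_j(\xi),\tag{3}$$
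where $\mu$ runs over the invariant probability measures on the edge shift of $\mathcal G_j$. Equivalently, $\langle\xi,f\rangle-\mathfrak p_j(\xi)r$ has pressure zero on that shift. Each $\mathfrak p_j$ is convex and real analytic.

The function $\max_j\mathfrak p_j$ is invariant under translation by $\Gamma^\perp$. Since the chain is balanced, it is positive off $\Gamma^\perp$ and proper modulo $\Gamma^\perp$. So the minimum is attained, say at $\xi^*$. Moreover $h\ge0$, with equality exactly when every block is a single cycle. Put
$$J=\{j:\mathfrak p_j(\xi^*)=h\},\qquad v_j=\nabla\mathfrak p_j(\xi^*),\qquad Q_j=\nabla^2\mathfrak p_j(\xi^*),\qquad W_j=\operatorname{range}Q_j .$$
By minimality, $0$ lies in the convex hull of $\{v_j:j\in J\}$.

If $\theta\perp W_j$, then $\langle\theta,f\rangle-\langle\theta,v_j\rangle r$ has zero variance and so is a coboundary on $\mathcal G_j$. Hence $\mathfrak p_j$ is affine in the direction $\theta$. For $j\in J$ and $\theta$ in a small ball $U$ about $0$, we therefore have
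$$s_j(\theta):=\mathfrak p_j(\xi^*+i\theta)-h=i\langle\theta,v_j\rangle+\psi_j(\theta),\qquad \psi_j(\theta)=-\tfrac12\langle\theta,Q_j\theta\rangle+O(|\theta_j|^3),\tag{4}$$
where $\psi_j$ depends only on the orthogonal projection $\theta_j$ of $\theta$ to $W_j$. We take $U$ so small that $\operatorname{Re}\psi_j\le-c\langle\theta,Q_j\theta\rangle$.

Let $\emptyset\ne S\subset J$, and let $x\in[0,1]^S$ have $\max x_j=1$. One should think of $T^{x_j}$ as the time spent in $\mathcal G_j$. For $y>0$, define
$$W_x(y)=\sum_{x_j\ge2y}W_j,\qquad K_x(y)=W_x(y)+\sum_{x_j\ge y}\mathbb R_{\ge0}\,v_j .$$
Let $\mathcal X_S$ be the set of $x$ such that $-v_j\in K_x(x_j)$ whenever $x_j>0$. This set is closed. It is non-empty exactly when $0$ is in the convex hull of $\{v_j:j\in S\}$. In that case, set
$$E(x)=\sum_jx_j-\int_0^1\dim K_x(y)\,dy,\qquad a_S=\max_{\mathcal X_S}E-1,\qquad b_S=\dim\{x\in\mathcal X_S:E(x)=a_S+1\}.\tag{5}$$

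The hyperplanes $x_i=x_j$, $x_i=2x_j$, $x_i=0$ and $x_i=1$ cut the domain into cells, and $\mathcal X_S$ is a union of cells. The function $E$ is continuous, and on each cell it is linear with coefficients in $\frac12\mathbb Z$. At a vertex, each non-zero coordinate is tied to the value $1$ by a sequence of these equations, so it is a power of $\frac12$. Thus **$a_S$ is a dyadic rational**.

Extending $x$ by zeros shows that $(a_S,b_S)$ is non-decreasing in $S$ for the lexicographic order. Write
$$\Theta(T)=(2+|T|)^{a_J}\big(\log(2+|T|)\big)^{b_J}.$$

For $t\in\mathbb R_{\ge0}^S$, put
$$v(t)=\sum t_jv_j,\qquad Q(t)=I+\sum t_jQ_j,\qquad D(t)=(\det Q(t))^{-1/2},\qquad \rho(t)=|Q(t)^{-1/2}v(t)| .$$
Let $\Delta_S(T)$ be the simplex $\sum t_j=T$, with Lebesgue measure in any $|S|-1$ of the coordinates. Define
$$B_S(T,R)=\int_{\Delta_S(T)}D\,\mathbf 1_{\{\rho\le R\}}\,dt,\qquad B_S^{(N)}(T)=\int_{\Delta_S(T)}D\,(1+\rho)^{-N}\,dt .$$

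**Lemma 2.** *Let $N$ be sufficiently large. If $\mathcal X_S\neq\emptyset$, then*
$$B_S(T,1)\asymp B_S^{(N)}(T)\asymp T^{a_S}(\log T)^{b_S},\qquad\text{as }T\to+\infty .$$
*Otherwise $B_S^{(N)}(T)=O(T^{|S|-N/2})$.*

*Proof.* In the second case $\rho\ge c\sqrt T$ on $\Delta_S(T)$ for $T\ge1$, which gives the bound. Now suppose that $\mathcal X_S\ne\emptyset$.

*Scaling.* For $0<\lambda\le1$ we have $\lambda Q(t)\le Q(\lambda t)\le Q(t)$. Hence $\rho(\lambda t)\le\lambda^{1/2}\rho(t)$ and $D(\lambda t)\ge D(t)$, so
$$B_S(T,R)\le\lambda^{1-|S|}B_S(\lambda T,\lambda^{1/2}R).\tag{6}$$
In particular,
$$B_S^{(N)}(T)\le C\sum_{R=1,2,4,\dots}R^{2|S|-N}B_S(T/R^2,1).$$
So it is enough to estimate $B_S(T,1)$. By (6) again, it suffices to show that the integral of $D$ over $\{\sum t_j\asymp T,\ \rho\le R\}$ has order $T^{a_S+1}(\log T)^{b_S}$. We need the upper bound for $R=1$ and the lower bound for some fixed $R$.

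*One box.* Let $\tau_j=T^{x_j}$, and consider the ellipsoid
$$\mathcal E=\Big\{y\in\mathbb R^S:\ \sum y_j^2/\tau_j^2+|Q(\tau)^{-1/2}v(y)|^2\le1\Big\}.$$
By Sylvester's determinant identity,
$$D(\tau)\operatorname{vol}\mathcal E=c\,\prod_j\tau_j\cdot\det\Big(Q(\tau)+\sum\tau_j^2\,v_j\otimes v_j\Big)^{-1/2}.$$
The quadratic form on the right is comparable to $I+\sum_yT^{2y}\Pi_y$. Here $y$ runs over the positive numbers among the $x_j$ and $x_j/2$, and $\Pi_y$ is the orthogonal projection onto the span of $K_x(y)$. These projections are nested, so $D(\tau)\operatorname{vol}\mathcal E\asymp T^{E(x)}$.

On the box $\{1+t_j\asymp\tau_j\}$ we have $Q(t)\asymp Q(\tau)$. The part of the box where $\rho\le1$ lies in $C\mathcal E$, so it contributes $O(T^{E(x)})$. Conversely, suppose that some $t$ has $t_j\asymp\tau_j$ and $\rho(t)\le C$. Then the same bounds hold, with other constants, throughout $t+c\mathcal E$, and this set contributes at least $cT^{E(x)}$.

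*Which boxes contribute.* Let $x\in\mathcal X_S$. For each $j$ with $x_j>0$, choose from a fixed finite list a relation
$$v_j+\sum_{x_i\ge x_j}c_{ij}v_i\in W_x(x_j),\qquad c_{ij}\ge0 .$$
Multiply it by $T^{x_j}$ and sum over $j$. Put $t_j=1$ when $x_j=0$. This gives $t$ with $t_j\asymp T^{x_j}$ and $\rho(t)\le C$.

Conversely, we claim that if $1+t_j\asymp T^{x_j}$ and $\rho(t)\le1$, then $x$ is within $O(1/\log T)$ of $\mathcal X_S$. Suppose not, and take a sequence of counterexamples. Pass to a subsequence along which each of the affine functions defining the cells, multiplied by $\log T$, either stays bounded or tends to $\pm\infty$. Moving $x$ by $O(1/\log T)$, we may make the bounded ones vanish. Then $x$ stays in a single cell.

Fix $j$ with $x_j>0$, and reduce $T^{-x_j}v(t)$ modulo $W_x(x_j)$. The result tends to zero, because $\rho(t)\le1$ and $\sqrt{1+t_i}=o(T^{x_j})$ whenever $x_i<2x_j$. The terms with $x_i<x_j$ also tend to zero, while the coefficient of $v_j$ is of order one. So $-v_j$ lies in the closed cone $K_x(x_j)$. Thus $x\in\mathcal X_S$, a contradiction.

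*Summation.* The integral is therefore comparable to the sum of $T^{E(x)}$ over a net of mesh $1/\log T$ in $\mathcal X_S$. On each closed cell, $E$ falls at least linearly with the distance from the face on which it is largest. So the sum has order $T^{a_S+1}(\log T)^{b_S}$. ∎

Fix $N$ so large that Lemma 2 applies with $N/2$, and $B_S^{(N/2)}=o(\Theta)$ whenever $\mathcal X_S=\emptyset$. For a $C^{N+1}$ function $A$ supported in $U$, define
$$p_A(t)=\int A(\theta)\,e^{\sum_{j\in S}t_js_j(\theta)}\,d\theta,\qquad P_{S,A}(T)=\int_{\Delta_S(T)}p_A(t)\,dt,$$
with $P_{S,A}(T)=0$ for $T<0$.

To obtain limits, we use the following theorem of Comte, Lion and Rolin [9]; see also [8]. *If $F(s,\theta)$ is globally subanalytic and integrable in $\theta$, then $\int F(s,\theta)\,d\theta$ is a polynomial in globally subanalytic functions of $s$ and their logarithms.* Subanalytic functions of one variable have Puiseux expansions. So, as $s\to0^+$, such an integral either vanishes identically or is asymptotic to a non-zero multiple of $s^u(\log s)^n$, for some $u\in\mathbb Q$ and some integer $n\ge0$.

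**Lemma 3.** *(i) For $T>0$, we have $|P_{S,A}(T)|+T|P_{S,A}'(T)|\le C\|A\|_{C^{N+1}}B_S^{(N)}(T)$.*

*(ii) If $A$ is the product of an analytic function and a piecewise polynomial cutoff, then $P_{S,A}(T)/\Theta(T)$ converges as $T\to+\infty$.*

*(iii) Let $S$ be minimal subject to $B_S^{(N)}\asymp\Theta$. Let $\chi=\chi_0*\chi_0$, where $\chi_0\ge0$ is smooth, even and non-zero, with sufficiently small support. Then $\operatorname{Re}P_{S,\chi}(T)\ge c\,\Theta(T)$ for large $T$.*

*Proof.* (i) Substitute $\theta=Q(t)^{-1/2}\eta$. The Jacobian is $D(t)$, and the exponent becomes
$$i\langle\eta,Q(t)^{-1/2}v(t)\rangle+\Psi(\eta),\qquad \Psi(\eta)=\sum t_j\psi_j(Q(t)^{-1/2}\eta).$$
The map $\eta\mapsto\theta_j$ has norm $O((1+t_j)^{-1/2})$. By (4), every derivative of $\Psi$ is therefore $O(1+|\eta|^2)$, and $\operatorname{Re}\Psi\le C-c|\eta|^2$, uniformly in $t$. Integrating by parts gives
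$$|p_A(t)|\le C\|A\|_{C^{N+1}}\,D(t)(1+\rho(t))^{-N}.\tag{7}$$
Differentiating $p_A(\lambda t)$ at $\lambda=1$ multiplies the integrand by the exponent. One more integration by parts gives the same bound for this derivative. Since $P_{S,A}(T)=T^{|S|-1}\int_{\Delta_S(1)}p_A(Tu)\,du$, part (i) follows.

(ii) Write $P=P_{S,A}$ and take an integer $n>|a_J|+1$. For $s>0$,
$$F(s):=\int_0^\infty T^nP(T)e^{-sT}\,dT=\int A(\theta)\,(-\partial_s)^n\prod_{j\in S}\frac1{s-s_j(\theta)}\,d\theta .$$
The real and imaginary parts of the last integrand are globally subanalytic. By (i), $s^{n+1}F(s)/\Theta(1/s)$ is bounded as $s\to0^+$. By the theorem just quoted, it has a limit $L$.

Also by (i), the functions $u\mapsto P(\lambda u)/\Theta(\lambda)$, for $\lambda\ge2$, are equicontinuous on compact subsets of $(0,\infty)$. They are dominated by $C(u+1/u)^{|a_J|+1}$. Any limit $P_\infty$ as $\lambda\to\infty$ satisfies
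$$\int_0^\infty u^nP_\infty(u)e^{-su}\,du=L\,s^{-n-a_J-1}\qquad(s>0).$$
This determines $P_\infty$, so the whole family converges. Now take $u=1$.

(iii) Let $\tilde p$ be defined like $p_\chi$, but with the error terms in (4) omitted. Up to a constant, $\tilde p(t)$ is the expectation of $\hat\chi_0^{\,2}$ at a Gaussian vector with mean $v(t)$ and covariance $Q(t)-I$. So $\tilde p\ge0$. We may assume that $\hat\chi_0>0$ on the closed ball of radius $2\sqrt k$. Diagonalising $Q(t)$ then shows that $\tilde p(t)\ge cD(t)$ when $\rho(t)\le1$.

The substitution used in (i) gives $|p_\chi-\tilde p|\le CD\,(\min t_j)^{-1/2}$. Both functions also satisfy (7). Taking the geometric mean of these bounds,
$$|p_\chi-\tilde p|\le C(\min t_j)^{-1/4}D\,(1+\rho)^{-N/2}.$$
Thus the region $\min t_j>L$ contributes $O(L^{-1/4}\Theta)$ to the integral of $|p_\chi-\tilde p|$.

If $t_j\le L$, then $D$ and $1+\rho$ are comparable to their values at $t_j=0$. So the region $\min t_j\le L$ contributes $O_L(\sum_{S'\subsetneq S}B_{S'}^{(N)})$, which is $o(\Theta)$ by minimality. Hence $\operatorname{Re}P_{S,\chi}\ge cB_S(T,1)-o(\Theta)$, and Lemma 2 applies. ∎

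## 3. Counting in a Chain

We keep the notation of section 2. Fix $z\in\mathcal A^{\mathbb N}$ and a Lipschitz function $\varphi\ge0$. For $\beta\in\mathbb Z^k$, define a measure on $\mathbb R$ by
$$\nu_\beta=\sum_{w\in\mathcal C,\ f(w)=\beta}\varphi(wz)\,e^{\langle\xi^*,\beta\rangle-hr^w(z)}\,\delta_{r^w(z)} .$$
For $\operatorname{Re}s>0$, put
$$Z(\theta,s)=\sum_\beta e^{i\langle\theta,\beta\rangle}\int e^{-sl}\,d\nu_\beta(l).$$
Given $(\theta_0,\tau_0)\in\mathbb R^k\times\mathbb R$, let $S(\theta_0,\tau_0)$ be the set of $j\in J$ such that
$$\tau_0\,l(q)-\langle\theta_0,f(q)\rangle\in2\pi\mathbb Z\quad\text{for every closed path $q$ in }\mathcal G_j.\tag{8}$$

**Lemma 4.** *There are functions $A_S$ and $A$, analytic near the origin, such that for small $(\theta,s)$ with $\operatorname{Re}s>0$,*
$$Z(\theta_0+\theta,i\tau_0+s)=\sum_{\emptyset\ne S\subset S(\theta_0,\tau_0)}\frac{A_S(\theta)}{\prod_{j\in S}(s-s_j(\theta))}+A(\theta,s).\tag{9}$$
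*If $(\theta_0,\tau_0)=(0,0)$ and $\varphi>0$, then $A_J(0)>0$.*

*Proof.* Let $g=\langle\xi^*+i\theta,f\rangle-(h+s)r$. For a letter $e$, put $\mathcal L_eu(x)=e^{g(ex)}u(ex)$. Let $\mathcal L_j$ act on Lipschitz functions of pairs $(v,x)$, where $v$ is a vertex of $\mathcal G_j$ and $x\in\mathcal A^{\mathbb N}$, by
$$(\mathcal L_ju)(v',\cdot)=\sum_{e:v\to v'}\mathcal L_e\,u(v,\cdot).$$
To obtain $Z$, apply to $\varphi$, in order, the operators of the fixed paths $p_j$ and the appropriate entries of the resolvents $(I-\mathcal L_j)^{-1}$. Then evaluate at $z$.

Restrict to the pairs $(v,x)$ for which $x$ is a path in $\mathcal G_j$ starting at $v$. This turns $\mathcal L_j$ into the usual Ruelle operator of the edge shift. The points at which $\mathcal L_j^n$ evaluates a function lie within $\vartheta^n$ of that subshift. So, for $\operatorname{Re}s=0$, the spectral radius of $\mathcal L_j$ on the kernel of the restriction is at most $\vartheta$. Hence the two operators have the same spectrum near $1$, with multiplicities.

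By the complex Ruelle–Perron–Frobenius theorem [17, Chapter 4], $I-\mathcal L_j$ is invertible at $(\theta_0,i\tau_0)$ unless $j\in S(\theta_0,\tau_0)$. In that case, the Ruelle operator is conjugate to the one at $(0,0)$, by multiplication by a function of modulus one. It then has a simple isolated eigenvalue $\lambda_j(\theta,s)$ near $1$. Since $\partial_s\lambda_j\ne0$, the function $1-\lambda_j$ is $s-s_j(\theta)$ times a non-vanishing analytic function.

Thus the left side of (9) equals $\tilde A(\theta,s)/\prod_{j\in S(\theta_0,\tau_0)}(s-s_j(\theta))$, with $\tilde A$ analytic. Repeated use of the division
$$\tilde A(\theta,s)=\tilde A(\theta,s_j(\theta))+(s-s_j(\theta))\tilde A_1(\theta,s)$$
gives (9). Finally, if $\varphi>0$, then (2) shows that $Z(0,s)\asymp s^{-|J|}$ as $s\to0^+$. So $A_J(0)>0$. ∎

**Proposition 2.** *(i) We have $\nu_\beta([T,T+1])\le C(1+|\beta|)^C\,\Theta(T)$.*

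*(ii) If $g$ is continuous and decays faster than any power, then*
$$\int g(T-l)\,d\nu_\beta(l)=(C_g(T)+o(1))\,\Theta(T),\qquad\text{as }T\to+\infty,$$
*with $C_g$ almost periodic. If the chain comes from a flow satisfying $(*)$ and $h>0$, then $C_g$ is constant.*

*(iii) Suppose that $\varphi>0$ and that $\mathcal C$ contains a path of class $\alpha$. Then there is $L$ such that $\nu_\alpha([T-L,T+L])\ge c\,\Theta(T)$ for all large $T$.*

*Proof.* First let $\hat g\in C_c^\infty(\mathbb R)$. The measure $\sum_\beta\nu_\beta$ has polynomial growth, since $Z(0,s)=O(s^{-|J|})$. So Fourier inversion gives
$$\int g(T-l)\,d\nu_\beta(l)=\lim_{\epsilon\to0^+}\frac1{(2\pi)^{k+1}}\int_{\mathbb R}\int_{\mathbb T^k}Z(\theta,\epsilon+i\tau)\,e^{-i\langle\theta,\beta\rangle}\,\hat g(\tau)e^{i\tau T}\,d\theta\,d\tau .$$
Insert a finite partition of unity so fine that an expansion (9) holds on each piece. Take each member to be the product of a piecewise polynomial $C^{N+1}$ function of $\theta$ and a smooth function of $\tau$.

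The analytic remainders contribute rapidly decaying functions of $T$. The product $\prod_{j\in S}(s-s_j(\theta))^{-1}$ is the Laplace transform of $\int_{\Delta_S(T)}e^{\sum t_js_j(\theta)}dt$. Hence each of the other terms contributes a convolution
$$g_1*\big(e^{i\tau_0(\cdot)}P_{S,A_1}\big)(T).\tag{10}$$
Here $g_1$ is a Schwartz function, $A_1$ is as in Lemma 3(ii), and $\|A_1\|_{C^{N+1}}\le C(1+|\beta|)^{N+1}$.

Taking $g\ge0$ with $g\ge1$ on $[-1,1]$, we obtain (i) from Lemma 3(i). By Lemma 3(ii), the term (10) equals $(\kappa e^{i\tau_0T}+o(1))\Theta(T)$ for some constant $\kappa$. This proves the first part of (ii) for our $g$. The general case follows by approximation, using (i).

Suppose that $\kappa\ne0$ and $h>0$. Then $\mathcal X_S\ne\emptyset$, so there is a convex combination $\sum_{j\in S}c_jv_j=0$. It follows that $h=\sum c_j(h-\langle\xi^*,v_j\rangle)$. But $h-\langle\xi^*,v_j\rangle$ vanishes when $\mathcal G_j$ is a single cycle, so some block $\mathcal G_j$ with $j\in S$ is not a single cycle. If $\tau_0\ne0$, then (8) puts all the lengths $l(q)$ for this block in a finitely generated group. By Proposition 1(b), this contradicts $(*)$. So under $(*)$ only $\tau_0=0$ contributes, which completes (ii).

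For (iii), choose $S$ as in Lemma 3(iii), and freeze the paths $q_j$ for $j\notin S$. This gives a subchain with measures $\nu'_\beta\le\nu_\beta$, defined using the same $h$ and $\xi^*$. The proof of Lemma 4 applies to it with $S$ in place of $J$, so its coefficient $A_S$ at the origin has $A_S(0)>0$. Take $\chi$ as in Lemma 3(iii), and a non-zero $g\ge0$ with $\hat g$ smooth and supported near $0$. Put
$$\Phi(\beta)=\int\chi(\theta)A_S(\theta)^{-1}e^{i\langle\theta,\beta\rangle}\,d\theta .$$
The computation above, together with the minimality of $S$, gives
$$\sum_\beta\Phi(\beta)\int g(T-l)\,d\nu'_\beta(l)=g*P_{S,\chi}(T)+o(\Theta(T)).$$
The right side has real part at least $c\,\Theta(T)$. Since $\Phi$ and $g$ decay rapidly, (i) controls the tails on the left. Hence there is $L_0$ such that, for each large $T$, some $\beta$ with $|\beta|\le L_0$ satisfies
$$\nu_\beta([T-L_0,T+L_0])\ge c\,\Theta(T).$$

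It remains to replace $\beta$ by $\alpha$. We have $\alpha-\beta\in\Gamma$. Choose closed paths $c_j$ in $\mathcal G_j$, based at the start of $q_j$ and visiting every vertex of $\mathcal G_j$. Since $\Gamma$ is a group, $\alpha-\beta-\sum f(c_j)$ is a sum of classes of closed paths in the blocks. Splicing these into the $c_j$, we may assume that $\sum f(c_j)=\alpha-\beta$. Replacing each $q_j$ by $c_jq_j$ is an injection from paths of class $\beta$ to paths of class $\alpha$. By (2), it changes lengths by $O(1)$ and weights by a bounded factor. ∎

## 4. Proof of Theorems 1 and 2

*Proof of Theorem 1.* Sum $r(w^\infty)$ over the cyclic permutations of a primitive word. By Proposition 1, this gives
$$\mathcal N:=\sum_{w\in\mathcal W,\ f(w)=\alpha}r(w^\infty)\,\delta_{l(w)}=\sum_{\gamma,\,n\ge1:\ n[\gamma]=\alpha}l(\gamma)\,\delta_{nl(\gamma)} .\tag{11}$$
Let $Y(T)$ count the words in this sum with $l(w)\le T$, and let $Y'(T)$ count those which are proper powers.

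If $\alpha=0$, then $Y'(T)\le CTY(T/2)$. If $\alpha\ne0$, only finitely many exponents $n$ can occur. Suppose that $u_1^n$ and $u_2^n$ are counted by $Y'(T)$ and that $\mathsf m(u_1)=\mathsf m(u_2)$. Then $u_1u_2^{n-1}$ is counted by $Y(T+C)$, and it arises from $O(T)$ such pairs. Hence
$$Y'(T)^2\le CT\,Y(T+C)\qquad(\alpha\ne0).\tag{12}$$

Take the chains of Lemma 1, discarding those with no path of class $\alpha$. If none has a block, we are in the first case of the theorem. Otherwise, let $(h_\alpha,a+1,b)$ be the lexicographically largest of their triples $(h,a_J,b_J)$. The number $h$ depends only on the set of blocks in the chain, so $h_\alpha$ has finitely many possible values.

*Suppose that $h_\alpha>0$.* Fix $n$. For each word $u$ with $n$ letters, apply Proposition 2 to every chain, with $\varphi=r\mathbf 1_{[u]}$ and with a point $z$ beginning with $u$. If $w$ begins with $u$, then by (2), replacing $w^\infty$ by $wz$ changes the length and the weight in (11) by $O(\vartheta^n)$.

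Taking $n=0$, parts (i) and (iii) of Proposition 2 give
$$\mathcal N([0,T])\asymp e^{h_\alpha T}T^{a+1}(\log T)^b .$$
Letting $n\to\infty$ shows that part (ii) holds for the measure $e^{-h_\alpha l}\,d\mathcal N(l)$, with $\Theta(T)$ replaced by $T^{a+1}(\log T)^b$. By the bounds on $Y'$, the proper powers have exponential growth rate at most $h_\alpha/2$, and so they can be ignored. Removing the weight $l(\gamma)$ gives the stated order of $\pi(T,\alpha)$.

The test function $g(y)=e^{-h_\alpha y}\min\{\epsilon,\max(y+\epsilon,0)\}$ gives the assertion about $\int_T^{T+\epsilon}\pi(t,\alpha)\,dt$. Under $(*)$ the almost periodic function is constant. Since $\pi(T,\alpha)$ is monotone in $T$, letting $\epsilon\to0$ gives the asymptotic formula.

*Suppose that $h_\alpha=0$.* Then every block is a single cycle, and $Y(T)$ grows at most polynomially.

If $\alpha=0$, two distinct primitive words of class $0$ in $\mathcal W$ cannot have the same image under $\mathsf m$. Otherwise all their products would lie in $\mathcal W$, and $Y$ would grow exponentially. So we are in the first case.

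Now let $\alpha\ne0$. In a chain with cycles $c_1,\dots,c_m$, a path is specified by the numbers $n_j\ge0$ of turns around the $c_j$, and its length is $\sum n_jl(c_j)+O(1)$. The condition $f(w)=\alpha$ restricts $(n_j)$ to a coset of a lattice. Since the chain is balanced, this lattice contains a vector with all coordinates positive. Also $r(w^\infty)$ converges as $\min n_j\to\infty$. Counting lattice points in a dilated polytope gives $\mathcal N([0,T])\sim CT^{n'}$, for some integer $n'\ge1$.

The numbers $|w|$ that occur include an infinite arithmetic progression. Each $w$ has at least $c|w|$ distinct cyclic permutations, because its exponent as a power is bounded. Hence $n'\ge2$. By (12) the proper powers are negligible, and partial summation gives $\pi(T,\alpha)\sim C'T^{n'-1}$. ∎

*Proof of Theorem 2.* Choose integers $n\ge1$, $d\ge1$ and $m\ge0$ such that
$$a=-\frac d2+\frac{m-2}{2^{n+2}} .$$

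*The flow.* Let $V$ be a closed non-orientable hyperbolic surface. Its first Betti number can be any integer at least $2$. The unit tangent bundle $SV$ has the same real first homology as $V$, and the periodic orbits of the geodesic flow span this space as a cone. Choose two periodic orbits $\gamma^-,\gamma^+$ over two-sided geodesics, in one of two ways. In *type I* they are the two orientations of one geodesic with non-zero real class. In *type II* their classes are linearly independent.

We apply the blow-up and excision construction of Béguin, Bonatti and Yu [4]. Make a repelling DA bifurcation on $\gamma^-$ and an attracting one on $\gamma^+$, and remove tubular neighbourhoods of both. The result is a hyperbolic plug $P$, with an entrance torus and an exit torus transverse to the flow. Its maximal invariant set $\Lambda$ is a one-dimensional basic set, whose periodic orbits represent the same classes in $SV$ as before.

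The stable and unstable manifolds of $\Lambda$ meet the tori in filling laminations. These extend to foliations with two Reeb components, whose closed leaves are longitudes. As in the Franks–Williams example [10], the exit torus of one such plug can be glued to the entrance torus of another so that the foliations are transverse. The gluing matches meridians with meridians and longitudes with longitudes, up to sign. By [4, Theorem 1.5 and Proposition 1.6], gluing finitely many such plugs in a cycle gives a transitive Anosov flow, after an isotopy of the vector fields and gluing maps.

We glue the following plugs in cyclic order. The last two columns are explained below.

| Number of plugs | Betti number of $V$ | Type | Boundary classes | Direction of $v_j$ |
|---|---|---|---|---|
| $1$ | $d+1$ | I | $e_0$ | $0$ |
| $b$ | $3$ | I | $e_0$ | $e_0$ |
| one for each $i=1,\dots,n$ | $2$ | II | $e_{i-1},e_i$ | $e_{i-1}$ |
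| $m$ | $2$ | I | $e_n$ | $e_n$ |
| $1$ | $2$ | II | $e_n,e_0$ | not prescribed |

In the real homology of a plug of type II, both meridians vanish. In a plug of type I they agree up to sign. So all meridians vanish in the closed manifold $M$.

By Mayer–Vietoris, $H_1(M,\mathbb R)$ is the sum of a line, detected by intersection with one of the tori, and the spaces $H_j=H_1(SV_j,\mathbb R)$ amalgamated along the longitudes. It therefore has a basis in which each $H_j$ is spanned by its listed boundary classes $e_i$, together with further basis vectors belonging to no other plug.

*The time change.* The winding cycles of invariant measures on $\Lambda_j$ fill a neighbourhood of $0$ in $H_j$. So there is a closed 1-form $\omega$ such that the equilibrium state of $\omega(\dot\phi)$ on $\Lambda_j$ has winding cycle equal to a small positive multiple of the vector in the last column.

Put $\tau=\operatorname{Pr}(\omega(\dot\phi)|_{\Lambda_j})-\omega(\dot\phi)$, where $\operatorname{Pr}$ denotes pressure. By the variational principle, and since the equilibrium state has positive entropy, $\tau$ has positive integral for every invariant measure on $\Lambda_j$. After averaging along the flow, we may therefore assume that $\tau>0$ near $\Lambda_j$.

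Change the speed near $\Lambda_j$ by the factor $1/\tau$. Then $\Lambda_j$ has entropy $1$, and its measure of maximal entropy has winding cycle $v_j$ in the prescribed direction. Do this in every plug but the last, and give the last basic set entropy $\frac12$.

*Reduction to a chain.* By [6], each $\Lambda_j$ is conjugate to a suspension over the edge shift of a graph $\mathcal G_j$. Join these graphs in order to form a chain, in which each $q_j$ is a closed path at a fixed vertex. This chain is balanced.

Fix heteroclinic orbits from each $\Lambda_j$ to the next, each crossing a single torus once. By shadowing, a tuple $(q_j)$ determines a periodic orbit which crosses each torus once. Its length is $\sum l(q_j)+O(1)$, and its class is $\alpha+\sum f(q_j)$ for a fixed class $\alpha$.

Conversely, an orbit of class $\alpha$ crosses each torus exactly once, since all crossings are positive. Its passage through the $j$th plug stays near $\Lambda_j$, except for a bounded time at each end. So it determines a tuple $(q_j)$, with bounded errors in length and homology. By expansivity, both correspondences are bounded-to-one. Parts (i) and (iii) of Proposition 2 now give
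$$\pi(T,\alpha)\asymp e^{hT}T^{a_J}(\log T)^{b_J}$$
for this chain.

*The exponents.* The first block has $v_j=0$, so we may take $\xi^*=0$. Then $h=1$, and $J$ consists of all blocks but the last. Also $W_j=H_j$. Indeed, the classes of closed paths span $H_j$ as a cone, so no non-zero linear function on $H_j$ can agree on them with a multiple of the length.

Write $x_{(0)}$ for the coordinate of the first plug, and $x_{(i)}$ for that of the $i$th plug in the third row. All the $W_j$ are coordinate subspaces, and every non-zero $v_j$ is a positive multiple of some $e_i$. So $x\in\mathcal X_J$ if and only if $x_{(0)}=1$ and
$$x_j\le\tfrac12x_{(i)}\quad\text{whenever $v_j$ is a positive multiple of }e_i .$$
In the integral in (5), the vector $e_i$ contributes $x_{(i)}/2$, and every other basis vector of $H_j$ contributes $x_j/2$. Hence
$$E(x)=\frac{1-d}2+\frac12\sum_{i=1}^nx_{(i)}+\frac12\sum_{j\text{ in the fourth row}}x_j .$$
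The $b$ coordinates from the second row do not appear, and they range freely over $[0,\frac12]$. The maximum requires $x_{(i)}=2^{-i}$, and $x_j=2^{-n-1}$ in the fourth row. Therefore $b_J=b$ and
$$a_J=\frac{1-d}2+\frac{1-2^{-n}}2+\frac m{2^{n+2}}-1=a .\qquad∎$$

## References

1. N. Anantharaman, Counting geodesics which are optimal in homology, *Ergodic Theory Dynam. Systems* 23 (2003).
2. M. Babillot and F. Ledrappier, Lalley's theorem on periodic orbits of hyperbolic flows, *Ergodic Theory Dynam. Systems* 18 (1998).
3. C. Banderier and M. Drmota, Formulae and asymptotics for coefficients of algebraic functions, *Combin. Probab. Comput.* 24 (2015).
4. F. Béguin, C. Bonatti and B. Yu, Building Anosov flows on 3-manifolds, *Geom. Topol.* 21 (2017).
5. C. Bonatti and R. Langevin, Un exemple de flot d'Anosov transitif transverse à un tore et non conjugué à une suspension, *Ergodic Theory Dynam. Systems* 14 (1994).
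6. R. Bowen, One-dimensional hyperbolic sets for flows, *J. Differential Equations* 12 (1972).
7. R. Bowen, Symbolic dynamics for hyperbolic flows, *Amer. J. Math.* 95 (1973).
8. R. Cluckers and D. J. Miller, Stability under integration of sums of products of real globally subanalytic functions and their logarithms, *Duke Math. J.* 156 (2011).
9. G. Comte, J.-M. Lion and J.-P. Rolin, Nature log-analytique du volume des sous-analytiques, *Illinois J. Math.* 44 (2000).
10. J. Franks and B. Williams, Anomalous Anosov flows, in *Global Theory of Dynamical Systems*, Lecture Notes in Math. 819, Springer, 1980.
11. D. Fried, The geometry of cross sections to flows, *Topology* 21 (1982).
12. S. Garrabrant and I. Pak, Counting with irrational tiles, arXiv:1407.8222.
13. A. Katsuda and T. Sunada, Homology and closed geodesics in a compact Riemann surface, *Amer. J. Math.* 110 (1988).
14. A. Katsuda and T. Sunada, Closed orbits in homology classes, *Publ. Math. IHÉS* 71 (1990).
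15. S. Lalley, Closed geodesics in homology classes on surfaces of variable negative curvature, *Duke Math. J.* 58 (1989).
16. T. Marty, Partial section III: for Anosov flows, arXiv:2605.30956.
17. W. Parry and M. Pollicott, *Zeta functions and the periodic orbit structure of hyperbolic dynamics*, Astérisque 187–188 (1990).
18. R. Phillips and P. Sarnak, Geodesics in homology classes, *Duke Math. J.* 55 (1987).
19. M. Pollicott, Homology and closed geodesics in a compact negatively curved surface, *Amer. J. Math.* 113 (1991).
20. M. S. Risager and R. Sharp, Pairs of periodic orbits with fixed homology difference, arXiv:0806.0008.
21. R. Sharp, Closed orbits in homology classes for Anosov flows, *Ergodic Theory Dynam. Systems* 13 (1993).
22. S. Weinberg, High-energy behavior in quantum field theory, *Phys. Rev.* 118 (1960).
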